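\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lag}{\mathcal{L}}
\DeclareMathOperator{\sign}{sign}

\title{Constrained Nonconvex Composite Optimization:\\
Local Minimizers in Smoothed Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Methods for constrained composite optimization guarantee approximate stationarity, and may stop far from every local minimizer.
In the worst case, even exact stationary points of box-constrained quadratic programs are hard to compute.
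We show that a small random perturbation of the linear term changes the picture.
We allow nonconvex smooth data, a nonconvex separable piecewise-affine regularizer, and hard constraints that include complementarity and cardinality conditions.
Under a uniform linear independence condition, our method reaches, with high probability, a point from which Newton's method converges quadratically to a strict local minimizer of the perturbed problem.
The cost is quasi-polynomial in the problem parameters and the inverse noise level.
It is polynomial if, apart from equalities, there are only polylogarithmically many constraints and kinks.
The main tool is an isolation theorem for adaptively generated trial points, obtained by moving the linear term along a random walk.
Applications include exact local minimizers of box-constrained quadratic programs, local solutions of augmented-Lagrangian subproblems with no constraint qualification, and a smoothed polynomial algorithm for local max-cut on arbitrary graphs.
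\end{abstract}

\noindent\textbf{Key words.} Nonconvex composite optimization, local minimizers, smoothed analysis, complementarity constraints, augmented Lagrangian method.

\smallskip
\noindent\textbf{MSC codes.} 49M37, 65K05, 68Q25, 90C26, 90C60.

\section{Introduction}

This paper is about computing local minimizers of
\begin{equation}\label{eq:problem}
  \underset{x\in\R^n}{\text{minimize}}\quad
  \psi(x):=f(x)+a^\top x+\sum_{i=1}^p w_i|F_i(x)|
  \quad\text{subject to}\quad F(x)\in D,
\end{equation}
where $f:\R^n\to\R$ and $F:\R^n\to\R^p$ are $C^3$, the weights $w_i$ have arbitrary signs, and $a$ is a small random vector.
The set $D\subseteq\R^p$ is a \emph{sign set}: it is nonempty and closed, and whether $u\in D$ depends only on the signs of the components of $u$.
Equalities, inequalities, complementarity conditions and cardinality bounds all define sign sets.
Continuous separable piecewise-affine regularizers fit~\eqref{eq:problem} if we use one component of $F$ per breakpoint.
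Let $E$ be the set of indices $i$ such that $u_i=0$ throughout $D$, and let $m:=p-|E|$ be the number of components that are not equality constraints.

Problem~\eqref{eq:problem} has the constrained composite form addressed by the Envelopt method of De~Marchi and Orban~\cite{envelopt}, except that neither the regularizer nor $D$ need be convex.
They leave the combination of a nonconvex regularizer with hard constraints open.
Their guarantee is asymptotic stationarity, and their complexity bounds count subproblems rather than total work.
Stationarity can be a weak certificate: on a two-variable complementarity problem in~\cite{envelopt}, several solver configurations stop at a local \emph{maximizer} from about a quarter of the starting points.

One would like to compute a true local minimizer, to any accuracy, with a bound on the total work.
Hardness results stand in the way~\cite{murty,ahmadi,fearnley}.
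We show that they lose most of their force once the linear term is slightly random.
Let $K$ bound the dimensions, the data, the inverse noise level and the inverse of a linear independence constant.
With probability at least $1-1/K$, our method finds a point within distance $\epsilon$ of a strict local minimizer of~\eqref{eq:problem} in
\begin{equation}\label{eq:headline}
  K^{O(1+\log(m+1)/\log\log K)}+K^{O(1)}\log\log(1/\epsilon)
\end{equation}
operations.
The method sees only the perturbed objective, and need not know $f$ and $a$ separately.
We assume neither strict complementarity nor a second-order condition.
The analysis establishes both, with explicit margins, at the point that is found.

\subsection*{Contributions}

\begin{enumerate}
\item We prove that, if the linear term follows a random walk, then at a random time all trial points generated by an \emph{arbitrary} adaptive rule satisfy a quadratic growth inequality around the best one; see Theorem~\ref{thm:isolation}.
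\item We show that the number of nearly degenerate indices drops by a factor of $\log_2K$ whenever the scale of observation shrinks by a polynomial factor; see Lemma~\ref{lem:reduction}.
\item We establish~\eqref{eq:headline} with a method whose search phase keeps all constraints satisfied; see Theorem~\ref{thm:main}.
\item We derive consequences for quadratic programs, complementarity constraints, Envelopt subproblems and combinatorial local search; see Section~\ref{sec:extensions}.
\end{enumerate}

\subsection*{Related work}

Augmented-Lagrangian methods for nonconvex regularizers are studied in~\cite{djkm,demarchi,kanzow}.
They approach points that are stationary in a limiting sense, which does not exclude feasible descent directions.
Fast local convergence is available without a constraint qualification if one starts near a solution that satisfies a second-order condition; see~\cite{hang} for a recent account.
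Such results do not bound the work needed to get there.

Murty and Kabadi~\cite{murty} show that it is NP-hard to recognize a local minimizer of a quadratic over an orthant.
Ahmadi and Zhang~\cite{ahmadi} show that it is NP-hard to approximate one over a polytope.
Fearnley et al.~\cite{fearnley} prove that computing a KKT point of a box-constrained quadratic program is CLS-complete.
Methods that find approximate second-order points~\cite{nesterov,snap} have cost polynomial in the inverse tolerance, and their output need not be near a local minimizer.

It is classical that nondegeneracy holds for almost all perturbations~\cite{spingarn,scholtes,dil}, and Lu et al.~\cite{snap} use a random linear term for that purpose.
Those statements give no margins.
A union bound does not supply useful ones, because there may be exponentially many stationary points and an algorithm chooses among them after seeing the perturbation.

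Smoothed analysis is due to Spielman and Teng~\cite{spielman}.
Margins for \emph{global} minimizers under random costs are provided by the isolation lemma~\cite{mvv} and by the gap estimates of Beier and V\"ocking~\cite{beier}.
Theorem~\ref{thm:isolation} is a counterpart for the best point \emph{found so far}.
Its proof is related to the analysis of perturbed leaders in online learning~\cite{kalai}, where random-walk perturbations also appear~\cite{devroye}.

For local max-cut, which is PLS-complete~\cite{schaffer}, the flip heuristic is smoothed quasi-polynomial on arbitrary graphs~\cite{etscheid,chen} and smoothed polynomial on complete graphs~\cite{angel}.
From those works we borrow the idea of weighing a number of patterns against many simultaneous unlikely events.
We know of no earlier subexponential smoothed bound for local minimization in nonconvex quadratic programming, and of no earlier smoothed polynomial algorithm for local max-cut on arbitrary graphs.

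\subsection*{Notation}

Unmarked norms are Euclidean or the induced operator norms.
As in~\cite{envelopt}, $\nabla F(x)$ is the $n\times p$ matrix with columns $\nabla F_i(x)$.
For an index set $A$, the symbols $F_A$, $\nabla F_A$ and $y_A$ denote the corresponding components or columns, and $N_A(x):=\ker\nabla F_A(x)^\top$.
The feasible set is $\Omega:=\{x\mid F(x)\in D\}$, and $e_i$ is a coordinate vector.
We write $O^*(\alpha)$ for a scalar, vector or matrix of norm at most $K^C\alpha$, where $C$ is an absolute constant.

\section{Background}

The total variation distance between the laws of two random vectors is denoted $d_{\rm TV}$.

\begin{assumption}\label{asm:main}
A point $x_0\in\Omega$ and an integer $K\ge16$ are known, and
\begin{enumerate}[label=(\roman*)]
\item $n$, $p$ and $\|w\|_1$ are at most $K$, and $\|x\|\le K$ on $\Omega$;
\item $f$, $F$ and their first three derivatives have norm at most $K$ at all points within distance $1$ of $\Omega$;
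\item for each $x\in\Omega$ and $A=\{i\mid |F_i(x)|\le1/K\}$, we have $\|\nabla F_A(x)\beta\|\ge\|\beta\|/K$ for all $\beta$;
\item $\E\|a\|\le K$, and $d_{\rm TV}(a,a+s)\le K\|s\|$ for all $s\in\R^n$.
\end{enumerate}
\end{assumption}

Condition (iii) is a uniform version of LICQ, or of MPCC-LICQ when $D$ encodes complementarity.
Condition (iv) holds for $a\sim N(0,\sigma^2I)$ if $K\ge\max(1/\sigma,\sigma\sqrt n)$.
It holds for $a$ uniform on $[-\sigma,\sigma]^n$ if $K\ge\sqrt n\max(\sigma,1/\sigma)$.
Increasing $K$ preserves the assumption.

Because $D$ is closed and determined by signs, setting some components of a vector in $D$ to zero yields a vector in $D$.

For a linear term $a$, the Lagrangian is $\Lag(x,y;a):=f(x)+a^\top x+y^\top F(x)$.
Its Hessian in $x$, denoted $H(x,y)$, does not depend on $a$.
If $y_i=w_i\sign F_i(x)$ for all $i\notin A$, then the objective of~\eqref{eq:problem} equals
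\begin{equation}\label{eq:split}
  \Lag(x,y;a)+\sum_{i\in A}\big(w_i|F_i(x)|-y_iF_i(x)\big).
\end{equation}
When $A$ and the multipliers outside $A$ are fixed, we write
\begin{equation}\label{eq:Phi}
  \Phi(x,y_A):=\begin{bmatrix}\nabla f(x)+\nabla F(x)y\\ F_A(x)\end{bmatrix},
  \qquad
  M(x,y):=\begin{bmatrix}H(x,y)&\nabla F_A(x)\\ \nabla F_A(x)^\top&0\end{bmatrix}.
\end{equation}
Thus $M$ is the Jacobian of $\Phi$.
Its derivative is $O^*(1)$ as long as $x$ is within distance $1$ of $\Omega$ and $y=O^*(1)$.

We use the Newton--Kantorovich theorem in the following form.

\begin{proposition}[{\cite[Section~12.6]{ortega}}]\label{prop:kantorovich}
Let $\Psi$ have a $\gamma$-Lipschitz Jacobian on the ball of radius $2\alpha$ about $z_0$.
Suppose that $\|\Psi'(z_0)^{-1}\|\le\theta$, $\theta\|\Psi(z_0)\|\le\alpha$ and $\alpha\theta\gamma\le1/4$.
Then the Newton iterates from $z_0$ converge to a zero $\bar z$ of $\Psi$ in that ball, and $\|z_j-\bar z\|\le4\alpha\,2^{-2^j}$.
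\end{proposition}

\begin{lemma}\label{lem:standard}
Let $x\in\Omega$ and $A\subseteq\{i\mid |F_i(x)|\le1/K\}$.
\begin{enumerate}[label=(\alph*)]
\item If $y=O^*(1)$ and $H(x,y)\succeq\kappa I$ on $N_A(x)$, where $\kappa>0$ and $1/\kappa=O^*(1)$, then $M(x,y)^{-1}=O^*(1)$.
\item There is an absolute constant $C$ with the following property.
If $d\in N_A(x)$ and $\|d\|+\|u-F_A(x)\|\le K^{-C}$, then Newton's method from $\beta=0$ converges quadratically to a solution of $F_A(x+d+\nabla F_A(x)\beta)=u$, and $\beta=O^*(\|d\|^2+\|u-F_A(x)\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), consider $M(v,z)=(g,e)$.
The second block and Assumption~\ref{asm:main}(iii) bound the component of $v$ in $N_A(x)^\perp$.
The first block, projected on $N_A(x)$, then bounds the other component.
Finally, the first block and (iii) bound $z$.
For (b), the residual at $\beta=0$ is $O^*(\|d\|^2+\|u-F_A(x)\|)$, and the Jacobian there is within $O^*(\|d\|)$ of $\nabla F_A(x)^\top\nabla F_A(x)\succeq K^{-2}I$.
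Apply Proposition~\ref{prop:kantorovich}.
\end{proof}

We call $\mathcal R(x,A,d,u):=x+d+\nabla F_A(x)\beta$ in part (b) a \emph{restoration}.
It plays the role of a retraction in optimization on manifolds, and reduces to one linear solve if $F$ is affine.

We work in exact real arithmetic.
An \emph{operation} is an arithmetic step or comparison, a random draw, an evaluation of $f$, $F$ or their first two derivatives, a membership test in $D$, a symmetric eigendecomposition, or a restoration.

\section{Methodology}\label{sec:methodology}

The idea is to let the linear term wander while we keep the best point seen so far.
If a known competitor is nearly tied with the incumbent, the walk soon makes it better, and switching to it lowers the objective.
A walk with mean-zero steps does not raise the objective on average, so the total decrease available is bounded.
Near ties must therefore be rare.

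This section uses no smoothness.
Let $\Omega$ be any set in the ball of radius $R$ about the origin, let $x_0\in\Omega$, and let $\varphi:\Omega\to\R$ satisfy $\varphi(x_0)-\inf\varphi\le\Delta$.
Fix $\nu>0$ and an integer $T\ge1$, and define
\begin{equation}\label{eq:walk}
  b_0:=0,\qquad b_{t+1}:=b_t+\nu T^{-1/2}\xi_{t+1},\qquad
  \psi_t(x):=\varphi(x)+b_t^\top x,
\end{equation}
where the $\xi_t$ are independent standard Gaussian vectors.
A \emph{trial rule} $\mathcal P$ is a measurable map that assigns a finite subset of $\Omega$ to a point and an objective.
Starting from $S_0:=\{x_0\}$, set
\begin{equation}\label{eq:process}
  x_t\in\operatorname*{argmin}_{x\in S_t}\psi_t(x),
  \qquad S_{t+1}:=S_t\cup\mathcal P(x_t,\psi_t),
\end{equation}
where ties go to the point found first.
Let $\mathcal F_t$ be generated by $\xi_1,\dots,\xi_t$.
Both $x_t$ and $S_{t+1}$ are determined by $\mathcal F_t$.

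A \emph{typical time} is a random integer that is independent of the walk and uniform on $T$ consecutive integers in $[0,2T)$.
Let
\[
  G:=\Delta+2R\nu\sqrt n,
  \qquad
  W_{t,\ell}:=\psi_{t+\ell}(x_t)-\psi_{t+\ell}(x_{t+\ell})\ge0.
\]
Thus $W_{t,\ell}$ is the loss incurred by holding on to $x_t$ for $\ell$ steps.

\begin{lemma}\label{lem:regret}
If $t$ is a typical time and $1\le\ell\le T$, then $\E W_{t,\ell}\le G\ell/T$.
\end{lemma}

\begin{proof}
For deterministic $j$, let $v_j:=\E\psi_j(x_j)$.
The increment $b_{j+\ell}-b_j$ has mean zero and is independent of $x_j$.
Hence $\E W_{j,\ell}=v_j-v_{j+\ell}$, and $\{v_j\}$ is nonincreasing.
Moreover, $v_0=\varphi(x_0)$ and $v_{3T}\ge\inf\varphi-R\nu\sqrt{3n}$, so that $v_0-v_{3T}\le G$.
If $t$ is uniform on $\{s,\dots,s+T-1\}$, then
\[
  T\,\E W_{t,\ell}=\sum_{j=s}^{s+T-1}(v_j-v_{j+\ell})
  =\sum_{j=0}^{\ell-1}(v_{s+j}-v_{s+T+j})\le\ell G. \qedhere
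\]
\end{proof}

\begin{theorem}[Adaptive isolation]\label{thm:isolation}
Let $0<\delta<1$, $0<r\le R$, $\kappa:=\nu^2\delta/(32G)$ and $T\ge(\nu/(4\kappa r))^2$.
For any trial rule and any typical time $t$, with probability at least $1-\delta$,
\begin{equation}\label{eq:isolation}
  \psi_t(x')-\psi_t(x_t)\ge\kappa r\,\big(2\|x'-x_t\|-r\big)
  \qquad\text{for all }x'\in S_{t+1}.
\end{equation}
\end{theorem}

The constant $\kappa$ does not depend on $r$, on $T$ or on the number of trial points.
A longer run thus certifies the same curvature at a finer scale.

\begin{proof}
Let $\omega:=(4\kappa r/\nu)^2$.
Then $T\omega\ge1$, and $\omega\le1$ because $G\ge2R\nu$.
The integer $\ell:=\lfloor T\omega\rfloor$ satisfies $1\le\ell\le T$ and $\omega/2\le\ell/T\le\omega$.

Condition on $t$ and $\mathcal F_t$, and let $Z$ be the conditional expectation of $W_{t,\ell}$.
Take $x'\in S_{t+1}$ with $x'\ne x_t$, and put $e:=\psi_t(x')-\psi_t(x_t)$.
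Because $x'\in S_{t+\ell}$,
\[
  W_{t,\ell}\ge\psi_{t+\ell}(x_t)-\psi_{t+\ell}(x')=-e+X,
  \qquad X:=(b_{t+\ell}-b_t)^\top(x_t-x').
\]
The variable $X$ is centered Gaussian with standard deviation $\nu\sqrt{\ell/T}\,\|x'-x_t\|$.
We use this inequality on the event $X\ge0$, and $W_{t,\ell}\ge0$ elsewhere, to obtain
\[
  Z\ge-\frac e2+\frac{\nu\sqrt{\ell/T}}{\sqrt{2\pi}}\,\|x'-x_t\|.
\]
Since $\ell/T\ge\omega/2$, it follows that
\[
  e\ge\frac{4\kappa r}{\sqrt\pi}\,\|x'-x_t\|-2Z\ge2\kappa r\|x'-x_t\|-2Z.
\]
This holds for all $x'\in S_{t+1}$ with the same $Z$; the case $x'=x_t$ is trivial.
By Lemma~\ref{lem:regret} and Markov's inequality, $2Z\le2G\omega/\delta=\kappa r^2$ with probability at least $1-\delta$.
\end{proof}

The next result shows that, most of the time, the incumbent moves at a speed comparable to that of the linear term.

\begin{corollary}\label{cor:locality}
Let $\delta$ and $\kappa$ be as in Theorem~\ref{thm:isolation}.
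Let $0<\eta\le\min(1,R)$ be such that $T\ge(\nu/(4\kappa\eta))^2$ and $\ell:=T\eta^2$ is an integer.
If $s$ and $t=s+\ell$ are typical times, then with probability at least $1-2\delta$,
\[
  \|x_t-x_s\|\le\tfrac12\big(1+G/(\kappa\delta)\big)\,\eta.
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:regret}, $\psi_t(x_s)-\psi_t(x_t)\le G\eta^2/\delta$ with probability at least $1-\delta$.
Combine this with~\eqref{eq:isolation} for $r=\eta$ and $x'=x_s$.
\end{proof}

\section{Algorithm and convergence analysis}\label{sec:analysis}

We now return to~\eqref{eq:problem} under Assumption~\ref{asm:main}, and fix
\begin{equation}\label{eq:parameters}
  R:=K,\qquad\Delta:=K^7,\qquad\nu:=K^{-6},\qquad\delta:=K^{-4}.
\end{equation}
The constants of Section~\ref{sec:methodology} then satisfy $G=O^*(1)$, $\kappa\le1$ and $1/\kappa=O^*(1)$.

The results of that section hold at a random time, but we must solve one given problem.
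We therefore draw the walk in advance and shift it so that it ends at that problem.

\begin{algorithm}[Template]\label{alg:template}
The input consists of $\psi$, $x_0$, $T$ and a trial rule $\mathcal P$.
\begin{enumerate}[label=\arabic*.,nosep]
\item Draw $\tau$ uniformly from $\{T,\dots,2T-1\}$, and draw $b_0,\dots,b_\tau$ as in~\eqref{eq:walk}.
\item Define $\psi_t(x):=\psi(x)+(b_t-b_\tau)^\top x$, so that $\psi_\tau=\psi$.
\item Perform~\eqref{eq:process} for $t=0,\dots,\tau$, and return $x_\tau$.
\end{enumerate}
\end{algorithm}

The initial linear term in Algorithm~\ref{alg:template} is $a':=a-b_\tau$, which depends on the walk.
We call \emph{fixed model} the situation in which $a'$ is instead a deterministic vector with $\|a'\|\le K^5$.
The next lemma is the only place where the randomness of $a$ is used.

\begin{lemma}\label{lem:transfer}
Suppose that an event determined by $a'$, $\tau$ and the walk has probability at most $\pi$ in every fixed model.
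Then it has probability at most $\pi+2\delta$ in Algorithm~\ref{alg:template}.
\end{lemma}

\begin{proof}
Condition on $\tau$ and the walk, and apply Assumption~\ref{asm:main}(iv).
The triples $(a-b_\tau,\tau,\{b_t\})$ and $(a,\tau,\{b_t\})$ are at total variation distance at most $K\,\E\|b_\tau\|\le K\nu\sqrt{2n}\le\delta$.
In the second triple, $a$ is independent of the other entries, and $\|a\|\le K^5$ with probability at least $1-\delta$.
\end{proof}

From now on we work in a fixed model, and write $a_t:=a'+b_t$ for the linear term of $\psi_t$.
Section~\ref{sec:methodology} applies with $\varphi=\psi_0$, because $|\psi_0|\le K+K^6+K^2\le\Delta/2$ on $\Omega$.

Let $\Lambda:=K^{C_0}$, where the integer $C_0$ is a large absolute constant.
The proofs contain finitely many $O^*$ estimates, and their exponents do not depend on $C_0$.
We choose $C_0$ last, so that a quantity $O^*(\alpha/\Lambda)$ is negligible compared with $\alpha$ wherever this is needed.
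Let $L$ be the least nonnegative integer such that $(\log_2K)^L>m$, and set
\begin{equation}\label{eq:scales}
  \rho_l:=\Lambda^{-(2l+1)}\quad(0\le l\le L),\qquad
  \rho:=\rho_L,\qquad r:=\rho^5,\qquad T:=\rho^{-12}.
\end{equation}
Since $Tr^2\ge\Lambda^2$, Theorem~\ref{thm:isolation} applies to every radius in $[r,1]$.

Given $x\in\Omega$, a linear term $a$ and a threshold $0<\theta\le1/K$, the \emph{$\theta$-estimate} at $(x,a)$ is the pair $(A,y)$ defined by
\[
  A:=\{i\mid|F_i(x)|\le\theta\},\qquad
  y_i:=w_i\sign F_i(x)\ \ (i\notin A),\qquad
  y_A\ \text{minimizes}\ \|\nabla_x\Lag(x,y;a)\|.
\]
Note that $E\subseteq A$ and $\nabla_x\Lag(x,y;a)\in N_A(x)$.
We say that an index $i\notin E$ is \emph{$\theta$-degenerate} at $(x,a)$ if
\[
  |F_i(x)|\le\theta\qquad\text{and}\qquad\big||y_i|-|w_i|\big|\le\theta.
\]
For an inequality constraint with $w_i=0$, this means that the slack and the multiplier are both small.

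Our trial rule at $(x,a)$ generates the following points and keeps the feasible ones.
\begin{enumerate}[label=(T\arabic*)]
\item For each $\theta\in\{\rho_0,\dots,\rho_L,\rho^4\}$, form the $\theta$-estimate $(A,y)$ and an orthonormal eigenbasis of the restriction of $H(x,y)$ to $N_A(x)$.
For each basis vector $v$, generate $\mathcal R(x,A,\pm rv,F_A(x))$.
\item With $A$ taken from the $\rho^4$-estimate, generate $\mathcal R(x,A,0,\pm\rho^2e_i)$ for each $i\in A$.
\end{enumerate}
All these restorations are defined, by Lemma~\ref{lem:standard}(b).

\subsection{Convergence analysis}

Call a time $t$ \emph{good} if $\|b_t\|\le1$ and~\eqref{eq:isolation} holds with the radius $r$ of~\eqref{eq:scales}.
Whether $t$ is good is determined by $\mathcal F_t$.
A typical time is good with probability at least $1-2\delta$, by Theorem~\ref{thm:isolation} and Markov's inequality.

\begin{lemma}\label{lem:good}
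Let $t$ be good, let $\theta\in\{\rho_0,\dots,\rho_L,\rho^4\}$, and let $(A,y)$ be the $\theta$-estimate at $(x_t,a_t)$.
Then
\[
  y=O^*(1),\qquad\nabla_x\Lag(x_t,y;a_t)=O^*(r),\qquad
  H(x_t,y)\succeq\kappa I\ \text{ on }N_A(x_t).
\]
\end{lemma}

\begin{proof}
The bound on $y$ follows from $a_t=O^*(1)$ and Assumption~\ref{asm:main}(iii).
Write $x=x_t$, $g=\nabla_x\Lag(x,y;a_t)$ and $H=H(x,y)$.
A point generated by (T1) has the form $x'=x\pm rv+\nabla F_A(x)\beta$ with $\beta=O^*(r^2)$, and $\|x'-x\|\ge r$ by orthogonality.
We have $F_A(x')=F_A(x)$.
The other components keep their signs, because they change by $O^*(r)$, which is less than $\rho^4\le\theta$.
Hence $x'$ is feasible and belongs to $S_{t+1}$.
By~\eqref{eq:isolation}, \eqref{eq:split} and $\nabla F_A(x)^\top g=0$,
\[
  \kappa r^2\le\psi_t(x')-\psi_t(x)=\pm r\,g^\top v+\tfrac12r^2\,v^\top Hv+O^*(r^3).
\]
Adding the two inequalities gives $v^\top Hv\ge2\kappa-O^*(r)\ge\kappa$.
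Taken separately, they give $g^\top v=O^*(r)$.
The claims follow because the vectors $v$ form an eigenbasis on $N_A(x)$, and $g\in N_A(x)$.
\end{proof}

If no index is degenerate, the incumbent is next to a true local minimizer.

\begin{lemma}\label{lem:local}
Let $t$ be good, and suppose that no index is $\rho$-degenerate at $(x_t,a_t)$.
Let $(A,y)$ be the $\rho$-estimate there.
Then Newton's method for
\begin{equation}\label{eq:kkt}
  \Phi(x,y_A)+(a_t,0)=0,
\end{equation}
started at $(x_t,y_A)$, converges to a pair $(\bar x,\bar y_A)$, with error at most $2^{-2^j}$ after $j$ steps.
The point $\bar x$ is feasible, and
\begin{equation}\label{eq:growth}
  \psi_t(x')\ge\psi_t(\bar x)+\tfrac18\kappa\|x'-\bar x\|^2
  \qquad\text{for all }x'\in\Omega\text{ with }\|x'-\bar x\|\le\rho^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $x=x_t$.
We proceed in four steps.

\emph{Step 1: the components in $A$ are tiny.}
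Let $(A',y')$ be the $\rho^4$-estimate.
Then $A'\subseteq A$, and $y-y'$ is supported on $A$.
Lemma~\ref{lem:good} gives $\nabla F_A(x)(y-y')_A=O^*(r)$, so $y-y'=O^*(r)$.
An index $i\in A\setminus A'$ would satisfy $i\notin E$ and $|y'_i|=|w_i|$, and would be $\rho$-degenerate.
Thus $A'=A$, and
\begin{equation}\label{eq:margins}
  |F_i(x)|\le\rho^4\ \ (i\in A),\qquad
  |F_i(x)|>\rho\ \ (i\notin A),\qquad
  \big||y_i|-|w_i|\big|>\rho\ \ (i\in A\setminus E).
\end{equation}

\emph{Step 2: the multipliers have the right signs.}
For $i\in A$ and $s=\pm1$, call $(i,s)$ \emph{admissible} if $D$ contains the vector that equals $se_i$ on $A$ and $F(x)$ outside $A$.
This requires $i\notin E$.
For an admissible pair, consider the point $x'=\mathcal R(x,A,0,s\rho^2e_i)$ of (T2).
It satisfies $x'-x=O^*(\rho^2)$, so the signs outside $A$ are unchanged and $x'$ is feasible.
By~\eqref{eq:isolation}, \eqref{eq:split}, \eqref{eq:margins} and Lemma~\ref{lem:good},
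\[
  -\kappa r^2\le\psi_t(x')-\psi_t(x)=\rho^2(w_i-sy_i)+O^*(\rho^4).
\]
Hence $w_i-sy_i>-\rho$.
But $|w_i-sy_i|>\rho$ by~\eqref{eq:margins}, and so $w_i-sy_i>\rho$.

\emph{Step 3: Newton's method converges.}
The residual of~\eqref{eq:kkt} at $(x,y_A)$ is $O^*(\rho^4)$, and $M(x,y)^{-1}=O^*(1)$ by Lemmas~\ref{lem:standard}(a) and~\ref{lem:good}.
Proposition~\ref{prop:kantorovich} gives the stated rate, and $(\bar x,\bar y)=(x,y)+O^*(\rho^4)$, where $\bar y=y$ outside $A$.
The signs of $F(\bar x)$ are those of $F(x)$ with the components in $A$ set to zero, so $\bar x\in\Omega$.
The estimates above persist with half the margin:
\begin{itemize}[nosep]
\item $|F_i(\bar x)|\ge\rho/2$ for $i\notin A$;
\item $w_i-s\bar y_i\ge\rho/2$ for all admissible pairs;
\item $H(\bar x,\bar y)\succeq\frac12\kappa I$ on $N_A(\bar x)$.
\end{itemize}

\emph{Step 4: growth.}
Let $x'=\bar x+d\in\Omega$ with $\|d\|\le\rho^2$.
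The signs outside $A$ are unchanged.
If $i\in A$ and $F_i(x')\ne0$, then setting the other components in $A$ to zero shows that $(i,\sign F_i(x'))$ is admissible.
Therefore~\eqref{eq:split} gives
\[
  \psi_t(x')-\psi_t(\bar x)\ge\Lag(x',\bar y;a_t)-\Lag(\bar x,\bar y;a_t)+\tfrac12\rho\|F_A(x')\|_1.
\]
The component $d_1$ of $d$ orthogonal to $N_A(\bar x)$ is $O^*(\|F_A(x')\|+\|d\|^2)$.
Because $\nabla_x\Lag(\bar x,\bar y;a_t)=0$, the difference of Lagrangians is at least
\[
  \tfrac14\kappa\|d\|^2-O^*(\|d\|\|d_1\|+\|d\|^3)
  \ge\tfrac14\kappa\|d\|^2-O^*(\rho^2)\big(\|F_A(x')\|_1+\|d\|^2\big).
\]
The error terms are absorbed, and~\eqref{eq:growth} follows.
\end{proof}

\subsection{Degeneracy reduction}

It remains to remove degenerate indices.
Isolation alone does not do so, because activating a constraint with a small multiplier changes the objective only to second order.
Nor can we argue that each index is unlikely to be degenerate, because the algorithm chooses its active set after seeing the noise.
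The remedy is that, over a short time, this choice is confined to the indices that were already nearly degenerate.

For $0\le l<L$, let $\eta_l:=\rho_l/\Lambda$, so that $\rho_{l+1}=\eta_l/\Lambda$.
Define
\[
  t_L:=\tau,\qquad t_l:=t_{l+1}-T\eta_l^2\quad(0\le l<L).
\]
These are integers, and all are typical times because $\sum_l\eta_l^2\le1$.
Let $J_l$ be the set of $\rho_l$-degenerate indices at $(x_{t_l},a_{t_l})$.
Let $\mathcal E_l$ be the event that $t_l$ and $t_{l+1}$ are good and
\begin{equation}\label{eq:close}
  \|x_{t_{l+1}}-x_{t_l}\|\le\tfrac12\big(1+G/(\kappa\delta)\big)\eta_l,
  \qquad\|a_{t_{l+1}}-a_{t_l}\|\le\eta_l.
\end{equation}
By Corollary~\ref{cor:locality} and Markov's inequality, \eqref{eq:close} holds with probability at least $1-3\delta$.

\begin{lemma}\label{lem:reduction}
For $0\le l<L$, the probability that $\mathcal E_l$ occurs and $|J_{l+1}|>|J_l|/\log_2K$ is at most $\delta$.
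\end{lemma}

\begin{proof}
Write $s=t_l$, $t=t_{l+1}$ and $\eta=\eta_l$.
Condition on $\tau$ and $\mathcal F_s$.
We may assume that $s$ is good.
Let $(A^0,y^0)$ be the $\rho_l$-estimate at $(x_s,a_s)$.

\emph{Step 1: there are few patterns.}
Suppose that $\mathcal E_l$ occurs, and let $(A,y)$ be the $\rho_{l+1}$-estimate at $(x_t,a_t)$.
We have $F(x_t)-F(x_s)=O^*(\eta)$, which is smaller than $\rho_l/2$.
Hence an index outside $A^0$ lies outside $A$ and keeps its sign.
In particular, $y-y^0$ is supported on $A^0$.
Lemma~\ref{lem:good} at both times gives $\nabla F_{A^0}(x_s)(y-y^0)_{A^0}=O^*(\eta)$.
Thus, for an absolute constant $C_1$,
\begin{equation}\label{eq:ball}
  \|(x_t,y)-(x_s,y^0)\|\le K^{C_1}\eta\le\rho_l/2.
\end{equation}
If $i\in A^0\setminus J_l$, then either $i\in E$ or $\big||y_i|-|w_i|\big|>\rho_l/2$.
In both cases $i\in A\setminus J_{l+1}$.

Define the \emph{pattern} at time $t$ to consist of $A$, the set $B:=J_{l+1}\subseteq A$, and, for each $i\notin A$ and each $i\in B$, a value $\hat w_i\in\{w_i,-w_i\}$ nearest to $y_i$.
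We have shown that the pattern is predetermined outside $J_l$.
There are at most five possibilities for each index in $J_l$.
So the pattern belongs to a list of at most $5^{|J_l|}$ patterns that is determined by $\mathcal F_s$.

\emph{Step 2: each pattern confines the linear term to a thin set.}
Fix a pattern in the list with $|B|=k\ge1$.
Let $Q$ be the set of vectors $\tilde a\in\R^n$ that admit a \emph{witness}, that is, a pair $(x,y)\in\Omega\times\R^p$ within distance $K^{C_1}\eta$ of $(x_s,y^0)$ such that
\begin{gather*}
  \|\nabla_x\Lag(x,y;\tilde a)\|\le\rho_{l+1},\qquad
  |F_i(x)|\le\rho_{l+1}\ \ (i\in A),\qquad
  H(x,y)\succeq\kappa I\ \text{ on }N_A(x),\\
  y_i=\hat w_i\ \ (i\notin A),\qquad
  |y_i-\hat w_i|\le\rho_{l+1}\ \ (i\in B).
\end{gather*}
The set $Q$ is compact and is determined by $\mathcal F_s$ and the pattern.
If $\mathcal E_l$ occurs with this pattern, then $a_t\in Q$ by~\eqref{eq:ball} and Lemma~\ref{lem:good}.

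Suppose that $Q\neq\emptyset$, and fix one witness $(\hat x,\hat y)$.
Let $M:=M(\hat x,\hat y)$, so that $M^{-1}=O^*(1)$ by Lemma~\ref{lem:standard}(a).
Let $V$ be the range of $\nabla F_B(\hat x)$, which has dimension $k$.
We claim that every translate of $V$ meets $Q$ in a set of diameter $O^*(\rho_{l+1})$.

Let $\tilde a,\tilde a'\in Q$ have witnesses $(x,y)$ and $(x',y')$, and suppose that $\tilde a-\tilde a'=\nabla F_A(\hat x)\beta$ with $\beta$ supported on $B$.
Put $\zeta:=(x-x',(y-y')_A)$.
The Jacobian of $\Phi$ is $M+O^*(\eta)$ on the segment between the witnesses.
Therefore
\[
  M\zeta+O^*(\eta\|\zeta\|)=\Phi(x,y_A)-\Phi(x',y'_A)=-(\tilde a-\tilde a',0)+O^*(\rho_{l+1}).
\]
Since $(\tilde a-\tilde a',0)=M(0,\beta)$, we obtain
\begin{equation}\label{eq:slice}
  \zeta+(0,\beta)=O^*(\rho_{l+1}+\eta\|\zeta\|).
\end{equation}
The multiplier components of $\zeta$ indexed by $B$ are at most $2\rho_{l+1}$ in absolute value.
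The corresponding rows of~\eqref{eq:slice} thus give $\beta=O^*(\rho_{l+1}+\eta\|\zeta\|)$.
By~\eqref{eq:slice} again, the same bound holds for $\zeta$.
Because $\eta\le1/\Lambda$, it follows that $\zeta=O^*(\rho_{l+1})$, and then $\beta=O^*(\rho_{l+1})$.
This proves the claim.

\emph{Step 3: union bound.}
Given $\tau$ and $\mathcal F_s$, the vector $a_t$ is Gaussian with covariance $\nu^2\eta^2I$.
Its component in $V$ is independent of its component in $V^\perp$, and has density at most $(\nu\eta)^{-k}$.
By Step 2, for an absolute constant $C_2$,
\[
  \Pr(a_t\in Q)\le\big(K^{C_2}\rho_{l+1}/\eta\big)^k=\big(K^{C_2}/\Lambda\big)^k\le K^{-7k}.
\]
Let $k_0$ be the least integer greater than $|J_l|/\log_2K$.
Then $k_0\ge1$ and $5^{|J_l|}\le8^{|J_l|}\le K^{3k_0}$.
Summing over the patterns with $k\ge k_0$ bounds the probability in the statement by $K^{-4k_0}\le\delta$.
\end{proof}

\subsection{Complexity}

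\begin{theorem}\label{thm:main}
Let Assumption~\ref{asm:main} hold.
Run Algorithm~\ref{alg:template} with the parameters~\eqref{eq:parameters} and~\eqref{eq:scales} and the trial rule \textup{(T1)--(T2)}.
The algorithm performs
\[
  K^{O(L+1)}=K^{O(1+\log(m+1)/\log\log K)}
\]
operations, and all its iterates are feasible.
With probability at least $1-1/K$ over $a$ and the draws of the algorithm, there is a feasible point $\bar x$ such that
\begin{enumerate}[label=(\roman*)]
\item $\psi(x)\ge\psi(\bar x)+\frac18\kappa\|x-\bar x\|^2$ for all feasible $x$ with $\|x-\bar x\|\le\rho^2$, where $\kappa\ge K^{-O(1)}$ and $\rho\ge K^{-O(L+1)}$;
\item Newton's method for~\eqref{eq:kkt}, started from $x_\tau$ and its $\rho$-estimate, converges to $\bar x$ with error at most $2^{-2^j}$ after $j$ steps.
\end{enumerate}
In particular, a point within distance $\epsilon\in(0,1/4)$ of a strict local minimizer of~\eqref{eq:problem} is found within the bound~\eqref{eq:headline}.
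\end{theorem}

The failure probability can be made as small as desired by increasing $K$.
If $m\le(\log K)^{O(1)}$, then $L=O(1)$ and the cost is polynomial in $K$.
This covers unconstrained problems and any number of nonlinear equality constraints.
In general $m\le K$, so the exponent is $O(\log m/\log\log m)$ for $m\ge3$.

\begin{proof}
There are at most $2T$ iterations, and each generates $K^{O(1)}$ trial points.
Computing $x_t$ requires one pass through $S_t$.
The total is $T^2K^{O(1)}=K^{O(L+1)}$ operations.

Consider a fixed model.
With probability at least $1-(2(L+1)+3L+L)\delta$, all the times $t_l$ are good, \eqref{eq:close} holds for all $l<L$, and none of the events of Lemma~\ref{lem:reduction} occurs.
In that case
\[
  |J_L|\le|J_0|/(\log_2K)^L\le m/(\log_2K)^L<1,
\]
so $\tau$ is good and no index is $\rho$-degenerate at $(x_\tau,a_\tau)$.
Lemma~\ref{lem:local} then yields (i) and (ii) for the objective $\psi_\tau$.

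In Algorithm~\ref{alg:template} we have $\psi_\tau=\psi$.
By Lemma~\ref{lem:transfer} and $L\le K$, the failure probability is at most $(6L+4)\delta\le1/K$.
\end{proof}

\section{Extensions and applications}\label{sec:extensions}

\subsection{Quadratic programs and complementarity constraints}

If $f$ is quadratic and $F$ is affine, then~\eqref{eq:kkt} is linear, and one Newton step gives $\bar x$ exactly.
The following problem class is the one whose KKT points are CLS-complete to compute in the worst case~\cite{fearnley}.

\begin{corollary}
Let $n\ge3$ and $\sigma,\pi\in(0,1)$.
Let $P=P^\top$ and $q$ have entries in $[-1,1]$, and let $a\sim N(0,\sigma^2I)$.
With probability at least $1-\pi$, an exact strict local minimizer of $\frac12x^\top Px+(q+a)^\top x$ over $[0,1]^n$ can be computed in
$(n/(\sigma\pi))^{O(\log n/\log\log n)}$ operations.
\end{corollary}

\begin{proof}
Let $F$ consist of the $2n$ functions $x_i$ and $1-x_i$, and take $D=\R^{2n}_+$ and $w=0$.
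The gradients in Assumption~\ref{asm:main}(iii) are orthonormal.
Apply Theorem~\ref{thm:main} with $K$ a sufficiently large constant multiple of $n^2+\lceil1/\sigma\rceil+\lceil1/\pi\rceil$.
\end{proof}

A complementarity condition $0\le F_i(x)\perp F_j(x)\ge0$ defines a sign set.
Under uniform MPCC-LICQ, Theorem~\ref{thm:main} therefore produces strict local minimizers of programs with such constraints, and excludes the spurious stationary points mentioned in the introduction.
The method never enumerates the exponentially many branches at a biactive point, since (T2) tests only two moves per index.

\subsection{Envelopt subproblems without a constraint qualification}

Let $h(u):=\sum_iw_i|u_i|$ on $D$ and $h:=+\infty$ elsewhere.
For $\mu>0$ and a multiplier estimate $\hat y$, the lifted subproblem of Envelopt~\cite[Section~3]{envelopt} with hard bounds and a linear term $a$ is
\begin{equation}\label{eq:subproblem}
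  \underset{x\in[-1,1]^n,\ u\in\R^p}{\text{minimize}}\quad
  f(x)+a^\top x+h(u)+\hat y^\top(F(x)-u)+\tfrac1{2\mu}\|F(x)-u\|^2.
\end{equation}
As in the NCL formulation~\cite{ncl}, the residual $F(x)-u$ can be treated as a variable.
This supplies linear independence for any $F$, and turns $\hat y$ into a linear term.

\begin{corollary}\label{cor:envelopt}
Let $\mu,\sigma,\pi\in(0,1)$, and let $(a,\hat y)$ be Gaussian with mean $(0,\hat y_0)$ and covariance $\sigma^2I$.
Let $K_0\ge16$ bound $n$, $p$, $1/\mu$, $1/\sigma$, $1/\pi$, $\|w\|_1$, $\|\hat y_0\|$, and the norms of $f$, $F$ and their first three derivatives within distance $1$ of $[-1,1]^n$.
With probability at least $1-\pi$, a point within distance $\epsilon\in(0,1/4)$ of a strict local minimizer $(\bar x,\bar u)$ of~\eqref{eq:subproblem} can be computed in
\[
  K_0^{O(1+\log(n+p)/\log\log K_0)}+K_0^{O(1)}\log\log(1/\epsilon)
\]
operations.
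\end{corollary}

\begin{proof}
Use the variables $(x,v)$ with $v=F(x)-u$, and add the bounds $|u_i|\le U:=K_0^3$.
The result is an instance of~\eqref{eq:problem} with random linear term $(a,\hat y-\hat y_0)$ and constraint functions $u_i$, $U\pm u_i$ and $1\pm x_j$.
The point with $x=0$ and $u=0$ is feasible.
For each coordinate of $(x,u)$, at most one of these functions is near zero.
The map $(x,v)\mapsto(x,F(x)-v)$ is its own inverse, so its Jacobian has an inverse of norm at most $1+K_0$.
Hence Assumption~\ref{asm:main} holds with some $K=K_0^{O(1)}$ satisfying $K\ge2/\pi$, and Theorem~\ref{thm:main} applies.

With probability at least $1-\pi/2$, we have $\|\hat y-\hat y_0\|\le2\sqrt p/\pi$.
Then $U>|F_i(x)|+\mu(|w_i|+|\hat y_i|)$ for all $i$ and all $x$ in the box.
If $|u_i|=U$, decreasing $|u_i|$ with $x$ fixed preserves feasibility and lowers the objective.
The added bounds are thus inactive at every local minimizer.
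\end{proof}

If $h$ is convex, the minimizer in $u$ is unique and depends continuously on $x$.
In that case $\bar x$ is a strict local minimizer of the Moreau-envelope subproblem $f(x)+a^\top x+h_\mu(F(x)+\mu\hat y)$ over the box.
For any $h$ of the above form, fixing the residual shows that $\bar x$ is a strict local minimizer over the box of $f(x)+a^\top x+h(F(x)-\bar v)$, where $\bar v:=F(\bar x)-\bar u$.

\subsection{Combinatorial local search}

When distinct points are at least a unit distance apart, Theorem~\ref{thm:isolation} suffices on its own, and the cost is polynomial.
Consider a finite set of solutions $z$ with feature vectors $\phi(z)\in\mathbb Z^n$ and a neighborhood structure.
An \emph{improvement routine} takes a cost vector $c$ and a solution $z$, and returns a neighbor $z'$ with $c^\top\phi(z')<c^\top\phi(z)$ whenever one exists.

\begin{corollary}
Let $K\ge16$ bound $n$, $\|q\|$ and all $\|\phi(z)\|$, and let $a$ satisfy Assumption~\ref{asm:main}(iv).
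From any initial solution, a local optimum for the cost vector $q+a$ can be found with probability at least $1-1/K$, using $K^{O(1)}$ operations and calls to the improvement routine.
\end{corollary}

\begin{proof}
Run Algorithm~\ref{alg:template} on the feature vectors, storing a solution with each, and use the improvement routine as the trial rule.
Use~\eqref{eq:parameters}, $r=1$ and $T=\lceil(\nu/(4\kappa))^2\rceil=K^{O(1)}$.
In a fixed model, \eqref{eq:isolation} holds at time $\tau$ with probability at least $1-\delta$.
A strictly better neighbor returned at that time would have a feature vector at distance at least $1$ from that of the incumbent.
By~\eqref{eq:isolation}, it would be worse by at least $\kappa$, a contradiction.
Lemma~\ref{lem:transfer} bounds the failure probability by $3\delta\le1/K$.
\end{proof}

For max-cut, let $\phi(z)$ be the indicator vector of the cut edges, and negate the weights.
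On any graph with weights in $[-1,1]$ perturbed by independent $N(0,\sigma^2)$ noise, $\sigma\le1$, we obtain an exact local maximum cut with probability at least $1-\pi$.
The time is polynomial in the size of the graph, $1/\sigma$ and $1/\pi$.
This concerns Algorithm~\ref{alg:template}, and says nothing about the running time of the flip heuristic.

\section{Discussion and perspectives}\label{sec:discussion}

Our results are complexity statements.
We made no attempt to reduce the absolute constants, which are large, and we report no numerical experiments.
The guarantee applies to the perturbed problem, as is customary in smoothed analysis.

The main open question is whether~\eqref{eq:headline} can be made polynomial for all $m$.
The only superpolynomial loss comes from applying Lemma~\ref{lem:reduction} $L$ times, and we do not know whether it is necessary, even for box-constrained quadratic programs.

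Theorem~\ref{thm:main} requires uniform linear independence.
Corollary~\ref{cor:envelopt} dispenses with it only for the subproblem, at a cost that grows with $1/\mu$.
Perturbing the right-hand sides is the natural way to remove it altogether, but stored trial points then lose feasibility and Lemma~\ref{lem:regret} no longer applies.
Finally, the reduction lemma relies on the sign structure of $D$.
Theorem~\ref{thm:isolation} does not, and may be a starting point for semidefinite constraints and spectral regularizers.

\end{document}
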